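# Minimal surfaces with the area growth of two planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a connected, properly immersed minimal surface in $\mathbb R^3$ whose area grows more slowly than that of three planes has a unique limit tangent cone. If this cone is a plane of multiplicity two, then the surface is a catenoid. If it consists of two distinct planes, then the surface has two orthogonal planes of symmetry and is a bigraph over each of them. Nothing is assumed about the topology or the curvature of the surface.

*2020 Mathematics Subject Classification.* Primary 53A10; Secondary 49Q05, 53C42, 35R35.

## 1 Introduction.

How much of a complete minimal surface is determined by its behavior at infinity? For a surface in a bounded domain, this behavior is recorded by the limit set. By sweeping comparison surfaces through a thin shell, Martín and Meeks [11] showed that in certain domains no limit set is possible for a complete, properly immersed annular end, and they conjectured that the hypothesis on the topology is unnecessary. When the domain is all of $\mathbb R^3$ and the area grows quadratically, the limit set is replaced by the *limit tangent cones*, which are the varifold limits of $M/R_n$ as $R_n\to\infty$. Here too the known results depend on a hypothesis that controls the topology.

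Schoen [16] proved in 1983 that the catenoid is the only complete connected minimal surface of finite total curvature with two embedded ends. For properly embedded surfaces with two ends, Collin [6] replaced finite total curvature by finite topology. Meeks and Wolf [13] proved that a connected minimal surface with the area growth of two planes and an *infinite symmetry group* is a catenoid or a singly periodic Scherk surface. They conjectured that no symmetry is needed. A second conjecture, due to Meeks, asserts that a minimal surface of quadratic area growth has only one limit tangent cone; see [12] for both problems. Gallagher [7] proved uniqueness for surfaces confined to a suitable sublinearly growing region. The difficulty in both problems is that infinitely many handles, of unrelated sizes, may disappear in the limit. The regularity theorems of Simon [17] and of Becker-Kahn, Minter and Wickramasekera [4] have hypotheses that rule this out.

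The next theorem allows arbitrary handles. We call $M$ a **bigraph** over a plane if $M$ is symmetric in the plane and each open half of $M$ is a graph over a domain in it.

**Theorem 1.1.** *Let $M$ be a connected, properly immersed minimal surface without boundary in $\mathbb R^3$ such that*
$$\lim_{R\to\infty}\frac{\operatorname{Area}(M\cap\{|x|<R\})}{\pi R^2}<3 .$$
*Then $M$ is embedded, it has a unique limit tangent cone $\mathcal C$, and one of the following holds.*

1. *$\mathcal C$ is a plane of multiplicity one, and $M$ is a plane.*
2. *$\mathcal C$ is a plane of multiplicity two, and $M$ is a catenoid.*
3. *$\mathcal C$ is the union of two distinct planes, and $M$ is a bigraph over each of two orthogonal planes, parallel to the bisectors of $\mathcal C$.*

This proves Meeks' conjecture for area growth less than that of three planes, and the Meeks–Wolf conjecture whenever some limit tangent cone is supported on a plane. It does not prove all of the Meeks–Wolf conjecture: in case 3 we obtain the reflection symmetries of Scherk's surfaces, but not their periodicity.

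The main step is to find a plane of symmetry with no asymptotic description of $M$. We measure the failure of Alexandrov reflection, as in [9], and show that it decays when one passes to smaller scales. To do so we invert $M$ in large spheres and estimate the measure of the set of first contact points, much as Savin [15] does with paraboloids. Contacts near a handle are controlled by the Harnack inequality, as in [5]. The catenoid is then identified by means of Traizet's correspondence [19] with the one-phase free boundary problem and Weiss' monotonicity formula [20]. Degenerate solutions of that problem have been studied in [10].

## 2 Notation and the limits of $M$.

From now on $M$ is as in Theorem 1.1 and is not a plane. We pass to subsequences without comment, and use the following notation.

1. $\mathbb B(p,r)$ is an open ball in $\mathbb R^3$, and $x=(x',x_3)$ with $x'\in\mathbb R^2$.
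2. $\nu$ is a unit normal of $M$, and $A$ is the second fundamental form.
3. $\Theta(p,r)=\operatorname{Area}(M\cap\mathbb B(p,r))/\pi r^2$ and $\mathcal D(p,r)=2-\Theta(p,r)$. The monotonicity formula states that
$$\mathcal D(p,r_1)-\mathcal D(p,r_2)=\frac1\pi\int_{M\cap\{r_1<|x-p|<r_2\}}\frac{\langle x-p,\nu\rangle^2}{|x-p|^4}.\tag{2.1}$$
4. $\mathcal F$ is the closure, in the varifold topology, of the set of images of $M$ under similarities. It is compact, and closeness refers to a fixed metric on it.
5. A **pair of planes** is the sum of two planes with a common point. If they coincide, it is a **double plane**.
6. $\varrho(x)=\inf_{y\in M}\big(|x-y|+|A(y)|^{-1}\big)$. This function is positive and 1-Lipschitz.
7. $c$ and $C$ are positive constants which may change from line to line.

**Lemma 2.1.** *$M$ is embedded, $\mathcal D>0$, and $\mathcal D(p,r)\to0$ as $r\to\infty$. Every nonzero $V\in\mathcal F$ is a pair of planes or a smooth embedded surface of multiplicity one. In the second case, convergence to $V$ is smooth, and $V$ is a plane, two parallel planes, or a connected nonflat surface of density two at infinity.*

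*Proof.* The elements of $\mathcal F$ are stationary integral varifolds with area ratios less than 3 [1]. They define cycles modulo 2, because passing to the associated chain commutes with these limits [21]. The link of a cone in $\mathcal F$ is a finite geodesic net [3]. The number of edges at a vertex, counted with multiplicity, is even and less than 6. Four unit vectors in a plane with zero sum form two opposite pairs. Hence the link is a union of great circles, and the cone is a plane or a pair of planes.

Since $M$ is not a plane, its density at infinity is 2. If $\mathcal D(p,r)=0$, then (2.1) and analyticity would make $M$ a cone. So $\mathcal D>0$, and $M$ has no double points. If $V\in\mathcal F$ has a point of density 2, then $V$ is a cone about that point. Otherwise all its densities equal 1, and Allard's theorem [1] applies. Finally, a component of $V$ has density 1 at infinity if it is flat, and 2 if it is not. $\square$

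Write $\mathbb R^3-M=W\cup W'$, where $W$ and $W'$ are the two components, and let $\nu$ point out of $W$. When rescalings of $M$ converge to $V$, they also converge locally in the Hausdorff sense. The indicator functions of the rescalings of $W$ converge away from $V$, and by [21] their limit jumps exactly across the sheets of multiplicity one.

**Lemma 2.2.** *Suppose that $(M-p_n)/r_n\to V$.*

1. *If $\mathcal D(p_n,r_n)\to0$, then $V$ is a pair of planes through the origin.*
2. *If $p_n\in M$ and $r_n=\varrho(p_n)$, then $V$ is a pair of planes or a smooth nonflat surface. In $\mathbb B(0,1)$ the convergence is smooth, possibly with multiplicity two, so no two distinct planes of $V$ meet there.*

*Proof.* In item 1, (2.1) shows that $V$ is conical outside the unit ball, and Lemma 2.1 applies. In item 2, the rescaled surfaces satisfy $|A(y)|\le(1-|y|)^{-1}$ for $|y|<1$, and $|A|\ge\frac12$ somewhere in $\mathbb B(0,2)$. So they cannot converge smoothly everywhere to a flat limit. $\square$

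## 3 The angle between the two planes does not drift.

**Lemma 3.1.** *Given $\vartheta>0$, there exist $\delta,K>0$ with the following property. If a rescaling of $M$ is $\delta$-close to a pair of planes through the origin with angle at least $\vartheta$, then it satisfies*
$$\mathcal D(0,2)\le K\big(\mathcal D(0,\tfrac12)-\mathcal D(0,4)\big).$$

*Proof.* Let $j=\langle x,\nu\rangle$, and let $e^2$ be the integral of $j^2$ over $M\cap\{\frac12<|x|<4\}$. Then $e\to0$ as $\delta\to0$. By (2.1) it suffices to show that $\mathcal D(0,r)\le Ce^2$ for some $r\in[1,2]$.

By the Hardy–Littlewood maximal inequality, we can choose a regular value $r\in[1,2]$ of $|x|$ such that, after rescaling to $r=1$,
$$\int_{M\cap\{||x|-1|<s\}}j^2\le Ce^2s\qquad(0<s<\tfrac14).\tag{3.1}$$
Let $\Gamma=M\cap\mathbb S^2$. Letting $s\to0$ gives $\int_\Gamma j^2\le Ce^2$.

The function $j$ is a Jacobi field, and $|\nabla j|=|A|\,|x^T|/\sqrt2$. Let $N$ be large. If $x\in\Gamma$, $\varrho(x)\ge cs$ and $Ne^2\le s<\frac14$, then interior estimates and (3.1) give
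$$|j(x)|+s\,|A(x)|\le Ce\,s^{-1/2}.\tag{3.2}$$

Fix a small $\eta>0$. For $a\in\mathbb S^2$, call $(a,s)$ a *crossing* if $(M-a)/s$ is $\eta$-close to a pair of planes which contain $\mathbb Ra$ and have angle at least $\vartheta/2$. If $s$ is small, $\Gamma$ then meets $\mathbb B(a,s)-\mathbb B(a,s/8)$ in four almost radial arcs, along which $\varrho\ge cs$.

Let $s_0$ be small and $s_k=2^{-k}s_0$. If $\delta$ is small, there are two antipodal crossings of radius $s_0$, and away from them $\Gamma$ consists of four almost geodesic arcs. Start with either crossing. Suppose we have found crossings $(a_k,s_k)$ for $k\le m$, with $|a_k-a_{k-1}|\le s_k/10$ and $s_m\ge Ne^2$. By (3.1), for each fixed $\Lambda$,
$$s_m^{-2}\int_{M\cap\mathbb B(a_m,\Lambda s_m)}\langle a_m,\nu\rangle^2\le C\big(\Lambda/N+\Lambda^4s_0^2\big).$$
So, if $N$ is large and $s_0$ is small, $(M-a_m)/s_m$ is as close as we wish to an element of $\mathcal F$ which is invariant in the direction $a_m$. By Lemma 2.1 this element consists of planes. Since $(a_m,s_m)$ is a crossing, there are two of them, and they meet along a line near the origin. Let $a_{m+1}$ be the nearby point of $\mathbb S^2$ on the corresponding line. By (3.2), the normal $\nu$ varies along each of the four arcs by at most
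$$C\sum_{k\le m}e\,s_k^{-1/2}\le CN^{-1/2}.$$
So the new angle is still at least $\vartheta/2$, and $(a_{m+1},s_{m+1})$ is a crossing.

Continue until $s_m<Ne^2$, and now regard $N$ as fixed. We obtain points $a,b\in\mathbb S^2$ such that, outside two balls of radius $O(e^2)$ centered at them, $\Gamma$ consists of four arcs $\gamma_1,\dots,\gamma_4$ joining these balls. By (3.2), the geodesic curvature of $\gamma_i$ is at most $Ce\operatorname{dist}(\cdot,\{a,b\})^{-3/2}$.

Let $m_i\in\gamma_i$ be equidistant from $a$ and $b$. Integrating the curvature bound twice shows that $\gamma_i$ stays within $Ce$ of its tangent great circle at $m_i$, when both are parametrized by arc length. Two of these circles meet at an angle at least $\vartheta/2$. Therefore
$$|a+b|\le Ce,\qquad \int_{\gamma_i}x=2m_i+O(e).$$

Remove the two small balls from $M\cap\mathbb B(0,1)$, choosing their radii so that $M$ meets their boundaries in length $O(e^2)$. The conormal of the remaining domain has integral zero, and it equals $x+O(|j|)$ on $\gamma_i$. Hence $|\sum m_i|\le Ce$. Comparing $\gamma_i$ with the spherical distances from $m_i$ to $a$ and $b$, we find
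$$\sum\operatorname{length}(\gamma_i)\ge4\pi-\Big\langle a+b,\sum m_i\Big\rangle-Ce^2\ge4\pi-Ce^2 .$$
Finally, $2\pi\Theta(0,1)=\int_\Gamma\sqrt{1-j^2}\ge4\pi-Ce^2$. $\square$

For $\theta\in[0,\frac\pi2)$, put
$$t=\tan\theta,\qquad\mathcal C_\theta=\{x_3=tx_2\}+\{x_3=-tx_2\},\qquad W_\theta=\{|x_3|<t|x_2|\}.$$

**Lemma 3.2.** *One of the following holds.*

(A) *There are $\theta>0$ and orthonormal coordinates such that, whenever $\mathcal D(p_n,r_n)\to0$, we have $(M-p_n)/r_n\to\mathcal C_\theta$ and $(W-p_n)/r_n\to W_\theta$.*

(B) *After possibly exchanging $W$ and $W'$, whenever $\mathcal D(p_n,r_n)\to0$, every limit of $(M-p_n)/r_n$ is a double plane and $(W-p_n)/r_n$ tends to the empty set.*

*Proof.* Let $\phi(x)=\chi(|x|)\,x\otimes x$, where $\chi\ge0$ is a nonzero smooth function supported in $(1,2)$. Define
$$\mathcal N(p,r)=r^{-2}\int_M\phi\Big(\frac{x-p}r\Big).$$
A pair of planes through the origin is determined by its value of $\mathcal N$. The first variation formula for the field $\phi(x)x$, together with (2.1), gives
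$$|r\,\partial_r\mathcal N(p,r)|\le C\,\mathcal D(p,r)^{1/2}.$$
As long as Lemma 3.1 applies, $\mathcal D(p,4r)\le\frac K{K+1}\mathcal D(p,r/2)$. So on any such range of scales beginning at $r_0$, the total variation of $\mathcal N$ is at most $C\mathcal D(p,r_0)^{1/2}$.

Suppose that $\mathcal D(p_n,r_n)\to0$ and that $(M-p_n)/r_n$ tends to a pair $\mathcal C$ of distinct planes. By Lemma 2.2 and continuity in $r$, Lemma 3.1 applies at all scales $r\ge r_n$ for $n$ large. So $\mathcal N(p_n,r)$ converges as $r\to\infty$, to a value within $o(1)$ of that of $\mathcal C$. Limit tangent cones do not depend on the center. Hence $\mathcal C$ is the only limit tangent cone of $M$, and it is the only pair of distinct planes that can arise in this way. No such sequence can then tend to a double plane: increasing $r_n$ continuously would produce a pair of distinct planes different from $\mathcal C$.

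This proves the statements about $M$. Given the limit of the surfaces, there are only two possible limits for the rescalings of $W$, and continuity in $r$ shows that the choice is the same as at infinity. $\square$

In case (B) we put $\theta=0$. In case (A) either component may be called $W$; exchanging them replaces $\theta$ by $\frac\pi2-\theta$.

## 4 Pairs of points and mirrors.

**Definition 4.1.** Two points $(p,q)$ with $p_3>q_3$ form an **upper pair** if $p\in W$ and $q\in W'$. They form a **lower pair** if $p\in W'$ and $q\in W$. The **direction** of the pair is $(p-q)/|p-q|$, and its midpoint is denoted by $m$.

Let $L=4(1+t)$ and $Q(R)=\{|x'|<R,\ |x_3|<LR\}$. A **mirror** is a plane or a sphere $S$. We write $h$ for the signed distance to $S$, increasing upward, and $\mathbf n=\nabla h$.

The next lemma shows that Alexandrov's reflection property is stable under a small change of direction. Its proof adapts Korevaar's gradient estimate [8].

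**Lemma 4.2.** *There exist $\beta_0,C>0$, depending only on $L$, with the following property. Consider a rescaling of $M$ with $\overline W\cap Q(1)\subset\{|x_3|<L/2\}$. Let $S$ be a mirror through the origin with $|\mathbf n-e_3|+|\nabla\mathbf n|\le\beta\le\beta_0$ on $Q(1)$. Suppose that $h(p)+h(q)\le0$ for all upper pairs in $Q(1)$ lying on normal lines of $S$.*

*Then $h(p)+h(q)\le C\beta$ for every upper pair in $Q(1)\cap\{|x'|\le\frac12\}$ whose direction is within $\beta$ of $e_3$.*

*Proof.* By hypothesis, $\langle\mathbf n,\nu\rangle\ge0$ on $M\cap\{h>0\}$. If $S$ is a plane, let $J=\langle\mathbf n,\nu\rangle$. If $S$ is a sphere with center $o$ and radius $\rho$, let $J=\langle\mathbf n,\nu\rangle|x-o|/\rho$. In both cases $J$ is a Jacobi field. Since $M$ is neither a cone nor a cylinder, $J>0$ where $h>0$.

For $s>0$ put
$$\psi=(h-s)_+\,(e^{N\sigma}-1)_+,\qquad\sigma=\frac{x_3}{10L}+\frac45-|x'|^2 .$$
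This function has compact support in $M\cap Q(1)$. At a positive maximum of $\psi/J$ we have $\Delta\psi\le0$. On the other hand,
$$\Delta\psi=Ne^{N\sigma}\Big[2\langle\nabla h,\nabla\sigma\rangle+(h-s)\big(N|\nabla\sigma|^2+\Delta\sigma\big)\Big]+(e^{N\sigma}-1)\Delta h .$$
We have $\Delta\sigma\ge-4$ and $|\Delta h|\le2\beta$. If $J$ and $\beta$ are small, then $\langle\nabla h,\nabla\sigma\rangle\ge1/(20L)$, and so $\Delta\psi>0$ for $N=N(L)$ large. Thus $J\ge c$ at the maximum. Letting $s\to0$, we obtain
$$\langle\mathbf n,\nu\rangle\ge c\,h\qquad\text{on }M\cap\{h>0,\ |x'|\le\tfrac34\}.$$
Consequently, a path in this region which starts in $W$ and has velocity $-\mathbf n+v$, with $|v|\le ch/2$, stays in $W$.

Now let $(p,q)$ be a pair as in the statement, and suppose that $\mu=h(p)+h(q)>C\beta$ with $C$ large. Put $H=h(p)$. Then $H\ge\mu/2$ and $|p-q|\le3H$. If $h(q)\ge H/2$, the segment from $p$ to $q$ is a path of the above kind, so $q\in W$, which is false.

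Otherwise, note that $p$ is at distance $O(\beta H)$ from the normal line through $q$. We can therefore reach this line along such a path while lowering $h$ by $\mu/4$. The endpoint $\tilde p\in W$ lies above $q$, and $h(\tilde p)+h(q)=3\mu/4>0$. This contradicts the hypothesis. $\square$

## 5 $M$ has a plane of symmetry.

Given a unit vector $e$, use orthonormal coordinates with $e_3=e$. Define the **asymmetry**
$$\mathcal A(e,R)=\frac1R\Big(\sup_{\text{upper}}m_3-\inf_{\text{lower}}m_3\Big),$$
where the pairs are vertical and lie in $Q(R)$. We say that $(e,R)$ is **$\delta$-close** if, in some such coordinates, $M/R$ is within $\delta$ of $\mathcal C_\theta$ and $W/R$ is within $\delta$ of $W_\theta$ in $L^1(Q(1))$.

In that case $\mathcal A(e,R)$ tends to zero with $\delta$. It is also nonnegative, because the midpoint of a transverse vertical chord of $W$ is a limit of midpoints of both kinds of pairs.

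**Lemma 5.1.** *There exist $\delta,\tau\in(0,1)$ and $K>0$ such that, if $(e,R)$ is $\delta$-close, then some unit vector $e'$ satisfies*
$$|e'-e|\le K\mathcal A(e,R),\qquad\mathcal A(e',\tau R)\le\tfrac12\mathcal A(e,R).$$

*Proof.* The constants $\tau$ and $K$ are chosen at the end of the proof, and depend only on $\theta$. If the lemma fails, there are rescalings $M_n\to\mathcal C_\theta$, with $W_n\to W_\theta$, for which $\varepsilon_n=\mathcal A(e_3,1)$ is positive, tends to zero, and cannot be improved as stated. After a small vertical translation, the supremum and infimum in the definition of $\varepsilon_n$ are $\pm\varepsilon_n/2$.

For $x$ in the open unit disk, let $\overline u(x)$ be the largest upper limit of $m_3/\varepsilon_n$ along sequences of vertical upper pairs with $m'\to x$. Define $\underline u(x)$ in the same way from lower pairs and lower limits. Then $\overline u$ is upper semicontinuous, $\underline u$ is lower semicontinuous, and
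$$-\tfrac12\le\underline u\le\overline u\le\tfrac12 .$$
By compactness of $\Gamma$-convergence, we may assume that every value $\overline u(x)$ and $\underline u(x)$ is attained as a limit along the whole sequence.

Put $\|x\|^2=x_1^2+(1+t^2)x_2^2$. In this proof, "harmonic" refers to this Euclidean norm. We will show that $\overline u=\underline u$ and that this function is harmonic near the origin. Every statement about upper pairs has a counterpart for lower pairs, obtained by reversing $x_3$.

**Step 1: other directions.** *Let $S_n$ be mirrors with curvature $O(\varepsilon_n)$ such that $(\mathbf n-e_3)/\varepsilon_n\to(b(x'),0)$ uniformly on $Q(1)$. For upper pairs on normal lines of $S_n$ with $m'\to x$,*
$$\limsup m_3/\varepsilon_n\le\overline u(x)+t^2x_2\,b_2(x),\tag{5.1}$$
*and some sequence of such pairs has this value as its limit.*

If $tx_2\ne0$, then over a neighborhood of $x$ the surface $M_n$ consists of two graphs $f_n^\pm$ converging smoothly to $\pm t|x_2|$. The bounded functions $(f_n^++f_n^-)/2\varepsilon_n$ solve linear elliptic equations, so they converge smoothly. Their limit equals both $\overline u$ and $\underline u$. Intersecting the two graphs with a tilted line gives the claim.

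If $tx_2=0$, apply Lemma 4.2 in a cylinder of small radius $s$ about $x$, using a horizontal plane as the mirror. In the original scale the loss is $O(s\varepsilon_n)$, so letting $s\to0$ gives (5.1). Applying the lemma with a mirror parallel to $S_n$ bounds the vertical pairs in terms of the pairs on its normal lines, with the same loss. This shows that the bound is attained.

**Step 2: inversions.** Fix $\Lambda\ge50$ and put $\kappa=\Lambda\varepsilon_n$. For $|y|\le\frac12$ let $o=(y,1/\kappa)$, and let
$$\rho_n(y)=\inf\sqrt{|p-o|\,|q-o|},$$
the infimum being taken over upper pairs in $Q(0.9)$ which are collinear with $o$. For such pairs, $|p-o||q-o|=|m-o|^2-\frac14|p-q|^2$. If $m_3=O(\varepsilon_n)$, it follows that
$$\frac{\kappa^{-1}-\sqrt{|p-o||q-o|}}{\varepsilon_n}=\frac{m_3}{\varepsilon_n}-\frac\Lambda2|m'-y|^2+\frac\Lambda8|p-q|^2+o(1),$$
and also $|p-q|=2t|m_2|+o(1)$. Step 1, with $b(x)=\Lambda(y-x)$, now gives the uniform convergence
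$$\frac{\kappa^{-1}-\rho_n(y)}{\varepsilon_n}-\frac\Lambda2t^2y_2^2\ \longrightarrow\ U(y)=\max_x\Big(\overline u(x)-\frac\Lambda2\|x-y\|^2\Big).\tag{5.2}$$
The maximizers in (5.2) lie within $\sqrt{2/\Lambda}$ of $y$.

A limit $(p,q)$ of a minimizing sequence for $\rho_n(y)$ will be called a **contact** with center $y$. As $n\to\infty$, the points $p'$ approach the set of maximizers. In particular, contacts lie in the interior of $Q(0.9)$.

Let $S$ be the sphere with center $o$ and radius $\rho_n(y)$. The definition of $\rho_n$ implies the following facts.

* Each point of $W_n$ inside $S$ is joined to its inverse by a segment in $\overline{W_n}$.
* The points $p$ and $q$ lie on $M_n$, and $[p,q]\subset\overline{W_n}$.
* The inverse of $M_n$ is tangent to $M_n$ at $q$. If $p=q$, then $M_n$ meets $S$ orthogonally there.

Fix a small $\eta>0$. Call a contact **good** if
$$\nu_3(p)\ge\tfrac12\cos\theta\qquad\text{and}\qquad|p-q|\,|A|\le\eta\ \text{ on }M_n\cap\mathbb B\big(q,\tfrac14|p-q|\big).$$
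Otherwise call it **bad**.

**Step 3: the set of centers with a bad contact has measure tending to zero.** Let $(p_n,q_n)$ be bad contacts and $r_n=\varrho(p_n)$. Then $r_n\to0$, since otherwise smooth convergence would make the contacts good. Let $V$ be a limit of $(M_n-p_n)/r_n$, as in Lemma 2.2.

We first show that, if $s_n/r_n\to\infty$ and $s_n\le1$, then $(M_n-p_n)/s_n\to\mathcal C_\theta$. Since $V$ has density two at infinity, $\mathcal D(p_n,s_n)\to0$. So for $\theta>0$ the claim is Lemma 3.2. For $\theta=0$, the limit is a double plane and the limit of the regions is empty. If this plane is not horizontal, there are points of $W_n$ above $p_n$ at a height comparable to $s_n$. The segments joining them to their inverses show that the plane is vertical. It is horizontal when $s_n$ is bounded below, so by continuity in the scale it is always horizontal.

It follows that $|p_n-q_n|=O(r_n)$. Otherwise, taking $s_n$ comparable to $|p_n-q_n|$, we would find a vertical segment starting at the origin inside $\{|x_3|\le t|x_2|\}$. It also follows that $V$ is not a double plane, since such a plane would be horizontal and the contacts would be good. Thus either $V$ is smooth and nonflat with limit tangent cone $\mathcal C_\theta$, or $\theta>0$ and $V$ is a translate of $\mathcal C_\theta$.

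The rescaled spheres converge to a horizontal plane $\Pi$, and $V$ is symmetric in $\Pi$. For smooth $V$ this follows from the maximum principle at the limit of $q_n$, in its boundary version if this limit lies on $\Pi$. For a pair of planes it follows from the tangency.

We claim that there are constants $c_0,C$ such that, for $n$ large, any two bad contacts satisfy
$$|\tilde p-p|\le c_0\varrho(p)\quad\Longrightarrow\quad|\tilde y-y|\le C\varrho(p).\tag{5.3}$$
Take two sequences of bad contacts with $|\tilde p_n-p_n|\le c_0r_n$, and rescale as above. Both spheres converge to $\Pi$, because $V$ is not invariant under a vertical translation. If $V$ is smooth, let $V^-$ be the part of $V$ below $\Pi$. It is connected, since $V$ is connected and symmetric. If $V$ is a pair of planes, let $V^-$ be the lower open half-plane containing the limit of $q_n$. For $c_0$ small, this half-plane also contains the limit of $\tilde q_n$.

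Near compact subsets of the regular part of $\overline{V^-}$, write the inverse of $M_n$ in the first sphere as the normal graph of a function $v_n$ over $M_n$, measured into $W_n$. This function is nonnegative outside the sphere and zero on it. It vanishes at $q_n$ together with its gradient. The inverted surface has mean curvature $O(\kappa r_n)$, so $v_n$ solves a uniformly elliptic linear equation with right-hand side $O(\kappa r_n)$.

We use the Harnack inequality up to the boundary [18]. It states that a nonnegative solution with right-hand side $f$, vanishing on a smooth portion of the boundary, satisfies
$$\sup(v/d)\le C\big(\inf(v/d)+\|f\|_\infty\big)$$
on compact subsets of the union of the domain and this portion. Here $d$ is the distance to the boundary. We conclude that $v_n=O(\kappa r_n)$ near a fixed disk in $V^-$. The same holds for the function $\tilde v_n$ given by the second sphere.

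On bounded sets, each inversion differs by $O(\kappa r_n)$ from the reflection in a tangent plane of its sphere at a point near the origin. Let $\beta_n$ be the distance between these two planes, that is, the difference of their slopes plus the difference of their heights. Suppose that $\beta_n/\kappa r_n\to\infty$. Dividing $v_n-\tilde v_n$ by $\beta_n$, we find a nonzero Killing field
$$(\langle a,x'\rangle+a_0)\,e_3-x_3\,(a,0)$$
which is tangent to $V^-$, where $x_3$ is measured from $\Pi$. Then $\mathcal C_\theta$, or one of its planes, is invariant under vertical translations or under the rotations about a horizontal line. This is impossible since $\theta<\pi/2$. Hence $\beta_n=O(\kappa r_n)$. The centers of the spheres are at distance about $1/\kappa$ in the original scale, so (5.3) follows.

By Vitali's lemma, the points $p$ of the bad contacts are covered by balls $\mathbb B(p_i,c_0r_i)$, with $r_i=\varrho(p_i)$, such that the balls $B_i=\mathbb B(p_i,c_0r_i/5)$ are disjoint. By (5.3), the corresponding centers have outer measure at most $C\sum r_i^2$.

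If $\theta>0$, the balls $B_i$ lie in a shrinking neighborhood of the $x_1$-axis, so
$$\sum r_i^2\le C\sum\operatorname{Area}(M_n\cap B_i)\to0 .$$
If $\theta=0$, every limit $V$ is nonflat, so by compactness $\int_{M_n\cap B_i}(1-\nu_3^2)\ge c\,r_i^2$. The integral of $1-\nu_3^2$ over $M_n\cap Q(1)$ tends to zero. This completes Step 3.

**Step 4: good contacts.** Let $N_n(x')$ be the number of points of $M_n\cap Q(1)$ over $x'$ at which $\nu_3>0$. For almost every $x'$ there are equally many with $\nu_3<0$. We have $N_n\to1$ in $L^1_{\rm loc}$. For $\theta>0$ this follows from smooth convergence off the axis and convergence of the areas. For $\theta=0$, the first variation formula for horizontal fields gives
$$\Big|\int N_n\nabla\phi\Big|\le o(1)\,\|\nabla\phi\|_\infty ,$$
and the assertion is Allard's strong constancy lemma [2].

Near a good contact, write the sheets through $p$ and $q$ as radial graphs $o+e^{\phi_\pm(\omega)}\omega$, with $\omega\in\mathbb S^2$. The minimal surface equation is
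$$\Delta\phi_\pm-\frac{\nabla^2\phi_\pm(\nabla\phi_\pm,\nabla\phi_\pm)}{1+|\nabla\phi_\pm|^2}=2 .$$
The sum $\phi_++\phi_-$ has a local minimum at the contact. So there $\nabla\phi_+=-\nabla\phi_-=:\xi$, and $\mathcal H=\nabla^2(\phi_++\phi_-)\ge0$. Adding the two equations and using the inequality of the arithmetic and geometric means gives
$$\det\mathcal H\le4(1+|\xi|^2).\tag{5.4}$$

Put $r_\pm=e^{\phi_\pm}$. A displacement $do$ of the center changes $\phi_\pm$ by $\langle do,\nabla\phi_\pm-\omega\rangle/r_\pm$. Differentiating the equation $\nabla(\phi_++\phi_-)=0$, we obtain
$$\mathcal H\,dp^T=\Big[\Big(1+\frac{r_+}{r_-}\Big)(I+\xi\otimes\xi)+\Big(1-\frac{r_+}{r_-}\Big)\nabla^2\phi_-\Big]do^T,$$
where $T$ denotes projection onto $\omega^\perp$, and $dp^T=r_+d\omega+do^T$. Now $1-r_+/r_-=|p-q|/r_-$ and $|\nabla^2\phi_-|\le C(1+r_-|A(q)|)$. So the matrix in brackets is $2(I+\xi\otimes\xi)+O(\eta)$. By the implicit function theorem, the critical point equation determines $y$ locally as a smooth function of $p'$. By (5.4), the Jacobian of this function at the contact is at most $1+C\eta$ in absolute value.

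A point $p$ belongs to at most one good contact. Indeed, the direction $e$ of the contact is that of $\nu(p)-\nu(q)$. Two good contacts at $p$ have directions differing by $O(\kappa)$, so their segments leave $\overline{W_n}$ through the same sheet. Hence $|e-\tilde e|\le C|\nu(q)-\nu(\tilde q)|\le C\eta|e-\tilde e|$, and $e=\tilde e$.

The area formula and Step 3 now give the following estimate. If $Y$ is a compact set of centers, and $E_n$ is the set of points $p'$ of their good contacts, then
$$|Y|\le(1+C\eta)\,|E_n|+o(1).\tag{5.5}$$

**Step 5: the limit is harmonic.** Let $n\to\infty$ and then $\eta\to0$ in (5.5). We find that the maximizers in (5.2) corresponding to $y\in Y$ fill a set of measure at least $|Y|$. These maximizers are subgradients of the convex function $\frac12\|y\|^2+U(y)/\Lambda$. Its Hessian therefore has determinant at least 1, and so trace at least 2, almost everywhere. Thus $U$ is subharmonic. Since $U$ decreases to $\overline u$ as $\Lambda\to\infty$, the function $\overline u$ is subharmonic in $\{|x|<\frac12\}$. Similarly, $\underline u$ is superharmonic there.

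It remains to see that $\overline u=\underline u$ almost everywhere. For $\theta>0$ this was shown in Step 1. Let $\theta=0$, and let $x_0$ be a Lebesgue point of both functions. Choose a small disk $D$ about $x_0$ and a compact set $Y\subset D$ with $|Y|\ge0.9|D|$, on which
$$\overline u\ge\overline u(x_0)-\eta,\qquad\underline u\le\underline u(x_0)+\eta .$$
Take $\Lambda$ so large that all the relevant contacts project into a concentric disk of area $1.1|D|$. By (5.5) and its counterpart for lower pairs, the two sets of projections of good contacts overlap in a set whose measure is bounded below. For $n$ large, choose a point of the overlap over which $M_n\cap Q(1)$ has exactly two points.

These two points bound a single vertical chord of $W_n$. The chord shares an endpoint with each of the two contacts. Its other endpoint is within $C\kappa|p-q|=o(\varepsilon_n)$ of the other point of that contact, because the contact is good. By (5.2), and since $U\ge\overline u$, the height of its midpoint divided by $\varepsilon_n$ is at least $\overline u(x_0)-\eta-o(1)$. In the same way it is at most $\underline u(x_0)+\eta+o(1)$. Hence $\overline u(x_0)=\underline u(x_0)$.

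So $u=\overline u=\underline u$ is harmonic in $\{|x|<\frac12\}$, with $|u|\le\frac12$. Let $e'_n$ be the direction of $e_3+\varepsilon_n(b,0)$, where
$$b=-\big(\partial_1u(0),\ \partial_2u(0)/(1+t^2)\big).$$
By Step 1, the midpoint heights $\langle m,e_n'\rangle/\varepsilon_n$ of pairs with direction $e'_n$ are bounded in the limit by
$$u(x)+t^2x_2b_2+\langle b,x\rangle=u(0)+O(|x|^2),$$
from above for upper pairs and from below for lower pairs. Thus $\mathcal A(e'_n,\tau)\le(C\tau+o(1))\varepsilon_n$, where $C$ and the bound on $b$ depend only on $\theta$. Choosing $C\tau\le\frac14$ and $K$ larger than this bound gives a contradiction. $\square$

**Lemma 5.2.** *There are orthonormal coordinates in which $W=\{x'\in\Omega_0,\ |x_3|<u(x')\}$, where $u>0$ solves the minimal surface equation on a domain $\Omega_0$. Every limit tangent cone of $M$ is $\mathcal C_\theta$.*

*Proof.* Let $R_0$ be large and $R_i=\tau^{-i}R_0$. By Lemma 3.2, for each large $k$ there is a direction $e^k$ such that $(e^k,R_k)$ is $\delta_k$-close, with $\delta_k\to0$. Apply Lemma 5.1 repeatedly. This gives directions $e^k_i$, for $0\le i\le k$, with
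$$\mathcal A(e^k_i,R_i)\le2^{i-k}\mathcal A(e^k,R_k),\qquad|e^k_{i-1}-e^k_i|\le K\mathcal A(e^k_i,R_i).$$

We must check that $\delta$-closeness persists. In case (A) it does because the total change of direction tends to zero with $\delta_k$. In case (B), $M/R_i$ is as close as we wish to some double plane when $R_0$ is large. If $\delta$ is small, the previous step shows that this plane makes a small angle with $(e_i^k)^\perp$. The midpoints of the chords of $W$ lie near the plane, so the angle is at most $C\mathcal A(e^k_i,R_i)$ plus an error tending to zero as $R_0\to\infty$. So $(e^k_i,R_i)$ is again $\delta$-close.

As $k\to\infty$, the vectors $e_i^k$ converge to a vector $e$ independent of $i$. Since $W$ and $W'$ are open, $\mathcal A(e,R_i)=0$ for every $i$. After a vertical translation, all vertical upper pairs have $m_3\le0$ and all vertical lower pairs have $m_3\ge0$. Hence each point of $W$ is joined to its mirror image by a segment in $\overline W$. So $W$ is symmetric, and $\nu_3\ge0$ on $M\cap\{x_3>0\}$. By the maximum principle $\nu_3>0$ there. This half of $M$ is therefore a graph, and it is connected because $M$ is.

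In case (A), $e$ is the limit of the $e^k$, which we may take to be the vector $e_3$ of Lemma 3.2. In case (B), the limit tangent cones form a connected family of double planes, symmetric in $\{x_3=0\}$. The family contains a nonvertical plane, so it consists of $\mathcal C_0$ alone. $\square$

## 6 Proof of Theorem 1.1.

In case (A), apply Lemma 5.2 to each of the two components of $\mathbb R^3-M$. This gives item 3 of the theorem. From now on we assume case (B), so that $u(x')=o(|x'|)$. We must show that $M$ is a catenoid.

We first recall the correspondence of [19]. Put $\lambda=\sqrt{1+|\nabla u|^2}$. The rows of the positive definite matrix $(I+\nabla u\otimes\nabla u)/\lambda$ are closed forms. Up to sign, they are the conjugate differentials of $x_2$ and $x_1$ on $M$. They vanish along $\partial\Omega_0$, where the conormal is vertical. So they have a primitive $\Xi$, which extends continuously to $\mathbb R^2$ and is constant on each component of $\mathbb R^2-\Omega_0$.

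The map $z=x'+\Xi(x')$ is a homeomorphism of the plane which does not decrease distances. It is a translation on each component of $\mathbb R^2-\Omega_0$, and it is a conformal coordinate on the upper half of $M$; see [14, §5]. Let $\Omega=z(\Omega_0)$ and $K=\mathbb C-\Omega$. Let $w$ be the height $x_3$ as a function of $z$, extended by zero to $K$. Then $w$ is positive and harmonic in $\Omega$, and $|\nabla w|=|\nabla u|/(1+\lambda)$. Thus
$$|\nabla w|<1\text{ in }\Omega,\qquad|\nabla w|=1\text{ on }\partial\Omega,\qquad w(z)=o(|z|).$$

The measure $\mu=\Delta w$ is arc length on $\partial K$. Write $D_R=\{|z|<R\}$ and $P(R)=\mu(D_R)$, and let $\overline w(R)$ be the mean of $w$ on $\partial D_R$. Then $2\pi R\,\overline w{}'(R)=P(R)$, so $P(R)=o(R)$. Hence the components $K_i$ of $K$ are compact disks. We call them **holes**, and denote their perimeters by $P_i$. For $R$ large, a hole which meets $\overline{D_R}$ lies in $D_{2R}$.

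For such a hole, average $w$ over a circle of radius $R$ centered at a point of $\partial K_i\cap\overline{D_R}$. This gives
$$P_i\log(R/P_i)\le C\,\overline w(4R).\tag{6.1}$$
Since $4\pi|K_i|\le P_i^2$, $P_i=o(R)$ and $P(2R)\le C\overline w(4R)$, it follows that
$$|K\cap D_R|=o\big(\overline w(4R)^2\big).\tag{6.2}$$

Let $J=w-\langle z,\nabla w\rangle$, and define
$$m(R)=R^{-3}\int_{\partial D_R}wJ+R^{-2}|K\cap D_R|.\tag{6.3}$$
This is $\pi$ minus the Weiss energy. So, by [20],
$$m'(R)=-2R^{-4}\int_{\partial D_R}J^2 .\tag{6.4}$$
Since $w=o(|z|)$, the function $m$ decreases to zero.

**Lemma 6.1.** *For $R$ large, $R^{-2}|K\cap(D_{2R}-D_R)|\le C\big(m(R/2)-m(4R)\big)$.*

*Proof.* Take any sequence of points $p_n\in M\cap\{x_3=0\}$, and let $V$ be a limit of $(M-p_n)/\varrho(p_n)$. At scales much larger than $\varrho(p_n)$, the limits are symmetric double planes, by Lemma 3.2. By continuity in the scale they are horizontal. Since $\nu(p_n)$ is horizontal, $V$ is not a double plane.

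Thus $V$ is a smooth bigraph with limit tangent cone $\mathcal C_0$. The discussion above applies to $V$, so its holes are compact. It follows by compactness that the holes of $M$, rescaled to have perimeter one, form a smoothly precompact family, together with the function $w$ near their boundaries. In particular, for $z_i\in\partial K_i$ and every unit vector $e$,
$$\int_{\{|z-z_i|<P_i\}}(\partial_ew)^2\ge c\,P_i^2 .$$

On this disk, $J=-|z_i|\,\partial_ew+O(P_i)$, where $e=z_i/|z_i|$. Since $P_i=o(|z_i|)$, the integral of $J^2$ over the disk is at least $c|z_i|^2P_i^2$ when $|z_i|$ is large. The disk contains $K_i$. The lemma now follows from Vitali's lemma and (6.4). $\square$

Put $g=2\,\partial w/\partial z$. The boundary conditions give
$$\partial_{\bar z}g=\tfrac12\mu,\qquad\partial_{\bar z}(g^2)=-\partial_z1_K .$$
By Lemma 6.1, the integral of $|z|^{-2}$ over $K$ converges at infinity. The mean of $|g|^2$ over $D_R$ tends to zero. So Liouville's theorem gives
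$$g(z)^2=\frac1\pi\,\mathrm{p.v.}\!\int_K\frac{dA(\zeta)}{(z-\zeta)^2}.\tag{6.5}$$
This singular integral is of weak type $(1,1)$, and $P(R)\le CR^{-1}\int_{D_{2R}}|g|$. Hence Kolmogorov's inequality yields
$$\frac{P(R)^2}{R^2}\le C\,\frac{|K\cap D_{4R}|}{R^2}+C\sum_{k\ge2}\frac{|K\cap(D_{2^{k+1}R}-D_{2^kR})|}{4^kR^2}.\tag{6.6}$$

**Lemma 6.2.** *$P(R)=O(R^\varepsilon)$ for every $\varepsilon>0$.*

*Proof.* We have $\overline w=P/2\pi+\overline J$, where $\overline J$ is the circular mean of $J$. Averaging over radii and using (6.4), we get
$$\overline w(R)\le C\,P(2R)+CR\,\big(m(R)-m(2R)\big)^{1/2}.\tag{6.7}$$

We first show that $m(R)=O(R^{-\gamma})$ for some $\gamma\in(0,1)$. If not, there are $\gamma_n\to0$ and $R_n\to\infty$ such that $R^{\gamma_n}m(R)$ attains its maximum over $[1,R_n]$ at $R_n$. Put $m_n=m(R_n)$ and $R=R_n/100$. Then $m(R)-m(R_n)=o(m_n)$, and $m(sR)\le Cm_n/s$ for $1/R\le s\le1$.

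Lemma 6.1 and (6.6) give $P(16R)\le CR\sqrt{m_n}$. By (6.7), $\overline w(8R)\le CR\sqrt{m_n}$. Thus $w\le CR\sqrt{m_n}$ on $D_{2R}$, and $|K\cap D_{2R}|=o(R^2m_n)$ by (6.2). Now average (6.3) over the radii in $[R,2R]$, and use the Cauchy–Schwarz inequality and (6.4). This gives
$$m_n\le C\sqrt{m_n}\,\big(m(R)-m(2R)\big)^{1/2}+o(m_n)=o(m_n),$$
a contradiction.

So $m(R)=O(R^{-\gamma})$. Lemma 6.1, (6.6) and (6.7) then give $\overline w(R)=O(R^{1-\gamma/2})$. Put $\beta=1-\gamma/4$, and define the finite function
$$\widehat w(R)=\sup_{s\ge1}s^{-\beta}\,\overline w(sR).$$
Since $\beta<1$, (6.2) and (6.6) give $P(2R)=o(\widehat w(R))$. Hence $\overline w(2R)\le\overline w(R)+o(\widehat w(R))$. Applying this at every radius $sR$ shows that $\widehat w(2R)\le(1+o(1))\widehat w(R)$. So $\overline w(R)=O(R^\varepsilon)$ for every $\varepsilon>0$, and the same holds for $P$. $\square$

We now complete the proof of Theorem 1.1. By Lemma 6.2 and Liouville's theorem,
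$$g(z)=\frac1{2\pi}\int\frac{d\mu(\zeta)}{z-\zeta}.\tag{6.8}$$
The lemma also gives $\gamma_n\to0$ and $r_n\to\infty$ such that
$$P(sr_n)\le(1+o(1))\,s^{\gamma_n}P(r_n)\qquad\text{for all }s\ge1 .$$
Choose $R_n$ with $R_n/r_n\to\infty$ and $(R_n/r_n)^{\gamma_n}\to1$.

Let $\ell_n$ and $a_n$ be the total perimeter and the total area of the holes meeting $D_{r_n}$. The other holes meeting $D_{sR_n}$ have total perimeter $o(\ell_n)$ for each fixed $s$, and at most $Cs^{1/2}\ell_n$ for all $s\ge1$. Their total area is at most the square of their total perimeter. Therefore (6.8) and (6.5) give, locally in measure,
$$\frac{R_n\,g(R_nz)}{\ell_n}\to\frac1{2\pi z},\qquad\frac{R_n^2\,g(R_nz)^2}{\ell_n^2}-\frac{a_n}{\pi\ell_n^2z^2}\to0 .$$
Comparing the two limits, we obtain $4\pi a_n/\ell_n^2\to1$. On the other hand, $4\pi a_n\le\sum P_i^2\le\ell_n\max P_i$, where $i$ ranges over the holes meeting $D_{r_n}$. So one of these holes has perimeter $P_n^*=(1-o(1))\ell_n$.

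Let $d_n$ be the distance from this hole to the origin, and suppose that $d_n\to\infty$. Then $P_n^*\le d_n^{1/2}$ by Lemma 6.2, and (6.1) gives
$$\overline w(4d_n)\ge c\,P_n^*\log d_n .$$
But the other holes contribute only $o(P_n^*)$ to $P(4d_n)$. Integrating $2\pi R\,\overline w{}'=P$, we find
$$\overline w(4d_n)\le C+o(P_n^*)\log d_n+CP_n^* .$$
Since $P_n^*$ is bounded below, these two inequalities are incompatible.

So $d_n$ is bounded along a subsequence, and we may assume that the distinguished hole does not depend on $n$. Then it is the only hole, and it satisfies the isoperimetric inequality with equality. Hence $M$ meets its plane of symmetry orthogonally along a round circle. By uniqueness in Björling's problem, $M$ is a catenoid. This completes the proof of Theorem 1.1. $\square$

**Remark 6.3.** Case 3 of Theorem 1.1 occurs for every angle, as Scherk's singly periodic surfaces show. Reflection gives no direct comparison between two different handles of such a surface, and the argument of Section 6 uses $w=o(|z|)$ in an essential way. So our method says nothing about the spacing of the handles.

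By Theorem 1.1 and the theorem of [13], the Meeks–Wolf conjecture is equivalent to the following statement, which we have not proved.

**Conjecture 6.4.** *Let $M$ be a connected, properly embedded minimal surface whose limit tangent cone is a pair of distinct planes, and which is a bigraph over planes parallel to both bisectors. Then $M$ is invariant under a nonzero translation.*
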